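\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\epsilon}
\newcommand{\Oh}{\widehat O}
\newcommand{\Ot}{\widetilde O}
\newcommand{\dead}{\mathsf{dead}}

\begin{document}
\title{Deterministic Dynamic Maximal Matching:\\ Breaking the Polynomial Time Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dynamic set cover admits fast deterministic $(1+\eps)f$-approximation algorithms, where $f$ is the frequency. The classical route to the exact factor $f$ is a maximal matching, and fast algorithms for maintaining one assume an oblivious adversary. Already for graphs ($f=2$) the gap is polynomial: constant amortized update time is known against an oblivious adversary [Solomon, FOCS'16], while the best deterministic bound is $n^{1/2+o(1)}$ [Chuzhoy, Khanna and Song, STOC'26].

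We remove this polynomial gap. For every constant $\delta>0$, we give a \emph{deterministic} algorithm that explicitly maintains a maximal matching of a general $n$-vertex graph, under edge insertions and deletions, in $O(n^\delta)$ amortized update time.
\end{abstract}

\section{Introduction}
In dynamic set cover, elements arrive and depart, each lies in at most $f$ sets, and a cheap cover must be maintained. A long line of primal-dual algorithms led to the work of Bukov, Solomon and Zhang \cite{BSZ}. For constant $\eps$ and bounded costs, they maintain a $(1+\eps)f$-approximation in amortized time $O(f\log f)$ deterministically, and in expected amortized time $O(f\log^*f)$ against an adaptive adversary. These algorithms use the slack $\eps$ to postpone repairs until many updates can pay for them.

Assadi and Solomon \cite{AS} obtain the exact factor $f$ for unweighted instances by maintaining a \emph{maximal matching} in the hypergraph whose vertices are the sets and whose edges are the elements. Maximality leaves no slack, since one deletion can destroy it. Their algorithm copes by choosing matched edges at random, and it needs an oblivious adversary.

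Removing this assumption is a well-known problem already for $f=2$, where the input is a graph on $n$ vertices and $m$ edges. Against an oblivious adversary, amortized update times $O(\log n)$ \cite{BGS} and $O(1)$ \cite{Sol} are known. Deterministically, Neiman and Solomon \cite{NS} achieved $O(\sqrt m)$, which on dense graphs is the cost of scanning a neighborhood. Bernstein, Bhattacharya, Kiss and Saranurak \cite{BBKS} gave the first bounds sublinear in $n$, and Chuzhoy, Khanna and Song \cite{CKS} improved them to $n^{1/2+o(1)}$.

\begin{question}\label{q}
Can a maximal matching be maintained deterministically in $O(n^\delta)$ update time for every constant $\delta>0$?
\end{question}

\paragraph{Perspective: is randomness needed for maximality?}
The evidence pointed both ways. An \emph{approximately} maximal \emph{fractional} matching can be maintained deterministically in constant amortized time \cite{BK}. On the other hand, maximal independent set has polylogarithmic update time against an oblivious adversary, but a conditional $n^{1-o(1)}$ lower bound for combinatorial algorithms against an adaptive one \cite{BBFKS}.

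\subsection{Our result}
We answer Question~\ref{q} positively. Table~\ref{tab} compares the bounds.

\begin{theorem}\label{main}
For every constant $\delta>0$ there is a deterministic algorithm that maintains a maximal matching of an initially empty $n$-vertex graph, under edge insertions and deletions, in $O(n^\delta)$ amortized update time.
\end{theorem}

\noindent\textbf{Remark.} The matching is stored explicitly, and all its changes are reported. Its endpoints form a $2$-approximate vertex cover. We do not obtain a polylogarithmic bound, a worst-case bound, or a result for $f\ge3$.

\begin{table}[h]\centering
\begin{tabular}{|c|c|c|}\hline
reference & update time & deterministic?\\\hline
\cite{BGS} & $O(\log n)$ & no, oblivious adversary\\
\cite{Sol} & $O(1)$ & no, oblivious adversary\\
\cite{BBKS} & $\Ot(n^{3/4})$ & no, adaptive adversary\\\hline
\cite{NS} & $O(\sqrt m)$ (worst case) & yes\\
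\cite{BBKS} & $\Ot(n^{8/9})$ & yes\\
\cite{CKS} & $n^{1/2+o(1)}$ & yes\\
\textbf{new} & $O(n^\delta)$ for every $\delta>0$ & yes\\\hline
\end{tabular}
\caption{Fully dynamic maximal matching.}\label{tab}
\end{table}

\subsection{Technical and conceptual contribution}
\paragraph{Previous approach.}
The algorithms of \cite{BBKS,CKS} match almost all vertices in the dense part of the graph and scan a list of the exceptions. The cost of keeping this list short must be balanced against the cost of scanning it, which leads to polynomial bounds. We instead reduce the degrees by a factor $K=n^{1/L}$ in each of at most $L$ levels. A level spends $K^{O(1)}$ amortized time per update, but passes only $n^{o(1)}$ updates to the next level.

\paragraph{Clusters.}
In a graph of density $\alpha$ we find \emph{clusters}: vertex sets on which we maintain an exactly perfect matching, giving up only about one vertex per $\alpha$ edge deletions. A cluster is a deterministic substitute for a randomly chosen matched edge. Edges touching a cluster are covered, and what remains after packing clusters has arboricity about $\alpha$.

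\paragraph{Thieves and ports.}
A graph of low arboricity may still have vertices of high degree. Such a vertex becomes a \emph{thief}: it passes only some of its edges to the next level, and demands to be matched. Later levels may put all its neighbors into clusters, so a thief must be able to take a cluster vertex. Each cluster therefore exposes a few \emph{ports} to the next level. Taking a port simulates taking one of the roughly $K$ vertices that it represents.

\paragraph{Test sets.}
A cluster has no perfect matching if thieves take the whole neighborhood of one of its vertices. Random choices would avoid this, but we cannot afford to monitor neighborhoods. We construct $n^{o(1)}$ \emph{test sets} with two properties. Each meets every neighborhood in a cluster in a small fraction. Yet every large set of vertices, even one chosen afterwards, is hit by many test sets. Thieves use only polylogarithmically many test sets at a time.

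\paragraph{Ideas from earlier work.}
Letting a vertex of high degree steal a mate appears in \cite{BGS,NS,CKS}. Our local searches are in the spirit of edge-degree constrained subgraphs \cite{BS}, local flow balancing \cite{AL} and dynamic level decompositions \cite{BHNT}. Finding an embedding or a sparse cut through decremental shortest paths is a known technique; see \cite{CKPS}. We also use the logarithmic method \cite{BeS}, polynomial hashing \cite{CW}, and the results stated in the next section.

\section{Preliminaries}
Fix an integer $L\ge4$, let $K=\lceil n^{1/L}\rceil$, and assume that $n$ is large in terms of $L$. The notations $\Ot$ and $\Oh$ hide polylogarithmic and $n^{o(1)}$ factors. Hidden factors may depend on $L$, but \emph{the exponent in $K^{O(1)}$ is always an absolute constant}. Thus it suffices to achieve amortized time $K^{O(1)}$. We use a prime $r$ with $\log^{10}n\le r=n^{o(1)}$, fixed in Section~\ref{sec:assemble}.

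All auxiliary objects have size polynomial in $n$, and dictionaries are balanced search trees. For a set $S$ in an $N$-vertex multigraph, $\partial S$ is the set of edges leaving $S$, and $\|S\|=\min\{|S|,N-|S|\}$.

\subsection{Known tools}
All the following algorithms are deterministic.

\begin{fact}[Conditional expectations \cite{Rag}]\label{round}
Consider independent random choices from explicit lists, and polynomially many sums, to each of which every choice contributes a number in $[0,1]$. The choices can be fixed so that every sum, of mean $\mu$, is within $O(\sqrt{\mu\log n}+\log n)$ of $\mu$. The time is near-linear in the number of options and nonzero contributions.
\end{fact}

Whenever we \emph{draw} objects, we apply Fact~\ref{round} to the sums named in the text, scaled if necessary. No randomness is used.

\begin{fact}[Explicit expanders; see \cite{CGLNPS}]\label{exp}
There is a constant $c_0$ such that, on any vertex set, we can build in linear time a multigraph of maximum degree at most $c_0$ with $|\partial S|\ge\|S\|$ for all $S$.
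\end{fact}

\begin{fact}[\cite{Chu}]\label{apsp}
In an undirected $m$-edge graph under edge deletions, $n^{o(1)}$-approximate distance queries can be answered in $\Oh(1)$ time, with total update time $\Oh(m)$. A corresponding path is reported in $\Oh(1)$ time per edge.
\end{fact}

Call a digraph \emph{$\psi$-expanding} if every set $X$ of at most half its nodes has at least $\psi|X|$ leaving arcs and at least $\psi|X|$ entering arcs. The next fact combines directed expander pruning \cite[Theorem 6.1, Corollary 6.2]{BPS} with the path oracle for decremental directed expanders in \cite[Section 4]{BPS}.

\begin{fact}[\cite{BPS}]\label{bps}
Let a digraph with $N=n^{\Theta(1)}$ nodes and maximum degree $n^{o(1)}$ be initially $n^{-o(1)}$-expanding. Under arc deletions we can maintain, in total time $\Oh(N)$, a shrinking node set $Z$ that misses $\Oh(t)$ nodes after $t$ deletions. Given $u,v\in Z$, a directed $u$--$v$ path is returned in $\Oh(1)$ time.
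\end{fact}

\subsection{Basic data structures}
\paragraph{Buckets.}
A \emph{bucket structure} stores objects in $O(\log n)$ buckets, with at most $2^j$ objects in bucket $j$. An object may be removed from its bucket at no further cost. To \emph{queue} an object is to remove it and mark it for insertion. To insert the queued objects, find the smallest $j$ such that they fit into bucket $j$ together with the contents of buckets $0,\dots,j$. Merge all these objects into bucket $j$ and \emph{process} it from scratch. More than half of its objects are new or come from lower buckets. Hence $Q$ queuings cause $O(Q\log n)$ objects to be processed in total.

\paragraph{Test sets.}
Let $v_1,\dots,v_{\lceil\log n\rceil}$ be the bits of the name of vertex $v$. Given a \emph{shift} $c_v\in\mathbb F_r$ for each vertex, the $r^2$ \emph{test sets} are
\[
\Omega_{\lambda,\rho}=\Big\{v: c_v+\sum_{i\ge1} v_i\lambda^i=\rho\Big\},\qquad \lambda,\rho\in\mathbb F_r .
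\]

\begin{lemma}\label{test}
For any shifts and any set $U$ of at least $r$ vertices, an $\Omega(1/\log n)$ fraction of the test sets contain at least $|U|/(2r)$ vertices of $U$.
\end{lemma}
\begin{proof}
For a uniform test set $\Omega$, the variable $Z=|U\cap\Omega|$ has mean $|U|/r$. Distinct vertices have distinct polynomials, which agree in at most $\lceil\log n\rceil$ points. So $\mathbb E Z^2\le |U|/r+|U|^2\lceil\log n\rceil/r^2=O(\log n)(\mathbb EZ)^2$. Apply the Paley--Zygmund inequality.
\end{proof}

\section{Clusters}
An \emph{owner} of an edge is a designated endpoint. This section proves the following theorem.

\begin{theorem}\label{cluster}
Let $K^3\le\alpha\le K^L$ be an integer, and let $J$ be a simple bipartite graph with $m$ edges and maximum degree at most $K^2\alpha$. In time $K^{O(1)}m$ we can find disjoint vertex sets, called clusters, and assign owners to the edges touching no cluster so that each vertex owns at most $\alpha$ of them.

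Each cluster starts with some number $N\ge K^2$ of members and fixes their shifts. It supports batches of deletions. Deleting an edge between members causes damage $1/\alpha$, and deleting a member causes damage $1$. In response, the cluster may expel further members. After each batch:
\begin{enumerate}
\item[(a)] Both sides have equally many members. The number of members that have left is $\Oh(\text{total damage}+N/K)$. It is at most $N/r^2$, unless all have left.
\item[(b)] The user specifies a set $O$ of at most $N/10$ members, equally many on each side, contained in a union of at most $\log^4n$ test sets. The cluster maintains a perfect matching of undeleted edges on the members outside $O$.
\end{enumerate}
The set $O$ may change between batches, and has no effect on expulsions. The total time for the cluster is $K^{O(1)}\alpha N$, plus $\Oh(1)$ per vertex entering or leaving $O$.
\end{theorem}

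\paragraph{High-level idea.}
We extract nearly regular subgraphs that satisfy Hall's condition robustly. We sparsify them dynamically to degree $n^{o(1)}$, preserving this condition and keeping few edges into each test set. In the final graph, we repair the matching along short alternating cycles.

\paragraph{Notation.}
Consider a bipartite multigraph with sides $A,B$ and a given bound $D$ on its degrees. For $X\subseteq A$ and $Y\subseteq B$ write $\bar X=A\setminus X$, $\bar Y=B\setminus Y$, and
\[
\mu(X)=\min\{|X|,|\bar X|\},\qquad \nu(X,Y)=|Y|+4e(X,\bar Y)/D,
\]
where $e(\cdot,\cdot)$ counts edges. Functions on vertices extend to sets by summation. Counting edges gives
\begin{equation}\label{count}
\deg(Y)+2e(X,\bar Y)=\deg(X)+|\partial(X\cup Y)|.
\end{equation}
The graph is \emph{$\sigma$-spread} if each $a\in A$ has at most $\sigma D$ edges into each test set.

\subsection{Routing}
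\begin{lemma}\label{route}
For every $\phi=n^{-o(1)}$ there is $g=n^{o(1)}$ with the following property. Take a multigraph with $N$ vertices and degrees at most $D$, a list of vertex pairs in which each vertex occurs at most $c_0D$ times, and $z\ge1$. In time $\Oh(ND)$ we can either connect all but $zD$ pairs by simple paths that use each edge at most $g$ times, or find $S$ with $\|S\|\ge z/(6c_0)$ and $|\partial S|\le\phi D\|S\|$.
\end{lemma}
\begin{proof}
Let $a$ be the approximation factor in Fact~\ref{apsp}, let $R$ be a large constant times $\log n/\phi$, and let $c=\lceil12c_0aR/\phi\rceil$. While $k>zD$ pairs remain, run the following round on a fresh copy of the graph. Go through the pairs, connect each one whose distance estimate is at most $aR$, and delete an edge once it has been used $c$ times. If every round connects half of its pairs, we are done with $g=O(c\log n)$.

Otherwise, some round deletes a set $F$ of at most $kaR/c$ edges and leaves more than $k/2$ pairs at distance greater than $R$. Start with $S=\emptyset$. While $|S|<k/(2c_0D)$, one of these pairs avoids $S$. Grow balls around its two ends in the graph without $F$ and $S$. A ball stops when its next layer has at most $\phi/6$ times its size, which happens at radius below $R/2$. The two balls are disjoint, and we add the smaller one to $S$. Growing them in lockstep takes $O(D)$ time per vertex added.

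As $k\le c_0DN/2$, we end with $k/(2c_0D)\le|S|\le3N/4$, so $\|S\|\ge|S|/3\ge z/(6c_0)$. Moreover, $|\partial S|\le\phi D|S|/6+|F|\le\phi D|S|/3$.
\end{proof}

\subsection{Extraction}
\begin{lemma}\label{extract}
Let $J$ be as in Theorem~\ref{cluster}, with minimum degree above $\alpha$, and put $D=K^4\alpha$. In time $K^{O(1)}m$ we can find vertex-disjoint multigraphs covering a $K^{-O(1)}$ fraction of its vertices. Each has $N\ge2K^2$ vertices and degrees at most $D$, and consists of $O(D\log n/\alpha)$ copies of each of some edges of $J$. Its sides differ in size by at most $2N/K$. For either choice of the side $A$, and all $X,Y$,
\begin{equation}\label{init}
\nu(X,Y)\ge|X|+\phi_0\,\mu(X)-3N/K,
\end{equation}
where $\phi_0=n^{-o(1)}$ does not depend on $r$.
\end{lemma}
\begin{proof}
We work with edge weights $x_e$ whose \emph{loads} $\ell(v)=\sum_{e\ni v}x_e$ are at most $1$. Let $\zeta=1/(K\log^2n)$, and let $\xi$ be a sufficiently large constant times $\log n/\alpha$. Note that $\sqrt{\xi\log n}=o(\zeta)$.

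To \emph{equalize} a side, draw each of its vertices $v$ with probability $\ell(v)$. Discard the vertices not drawn, and multiply the weights at each drawn $v$ by $(1-\zeta)/\ell(v)$. Suppose that the new weights are at most $4\xi$ and that the loads on the opposite side are at least $1/9$. A load $\ell$ on that side has new mean $(1-\zeta)\ell$, so Fact~\ref{round} keeps it in $[\ell-2\zeta,\ell]$.

\emph{A nearly regular start.}
Assume $|A|\ge|B|$ and keep exactly $\alpha$ edges at each $a\in A$. Vertices of $B$ of degree below $\alpha/2$ carry at most half of these edges. So for some $d\in[\alpha/2,K^2\alpha]$, those of degree in $[d,2d)$ carry $m'=\Omega(\alpha|A|/\log n)$ edges. Keep only these edges. Repeatedly discard vertices of $A$ of degree below $m'/(4|A|)$, with $|A|$ its original size, and vertices of $B$ of degree below $d/4$. At least $m'/2$ edges survive. Give each weight $1/(2d)$, equalize $A$, and then equalize $B$. We obtain a set $V_0$ of $\Omega(|A|/(K^2\log n))$ vertices, with loads in $[1-3\zeta,1]$ and weights $O(\log n/\alpha)\le\xi/10^4$.

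\emph{Decomposition.}
The potential of a weighted graph on vertex set $V$ is
\[
\Gamma=\sum_e x_e\big(1-(x_e/\xi)^{1/4}\big)-|V|/4 .
\]
Initially $\Gamma\ge|V_0|/6$. Process each part, starting with $V_0$, as follows.
\begin{enumerate}
\item Discard edges of weight above $\xi$, and then repeatedly discard vertices of load below $1/4$. Neither operation decreases $\Gamma$. If the part is nonempty, it now has $N\ge1/(4\xi)$ vertices.
\item If some side has $\sum_v(1-\ell(v))>N/K$, equalize that side and return to step 1.
\item Otherwise, form a multigraph with $\lfloor x_eD\rfloor$ copies of each edge $e$. Apply Lemma~\ref{route}, with $\phi=1/\log^2n$ and $z=N/K$, to $D$ copies of each edge of the expander of Fact~\ref{exp} on the part. If a cut is returned, split the part along it and process both pieces. If not, output the multigraph.
\end{enumerate}
Consider a vertex of load $\ell$ on the side equalized in step 2, and let $y=\sum_{e\ni v}x_e(x_e/\xi)^{1/4}\le\ell$. Ignoring the factor $1-\zeta$, its expected effect on $\Gamma$ is
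\[
(1-\ell)/4-y(\ell^{-1/4}-1)\ \ge\ (1-\ell)/4-(\ell^{3/4}-\ell)\ \ge\ 0 .
\]
We include the potential and the number of drawn vertices among the sums in Fact~\ref{round}. Their errors are $O(\sqrt{N\log n})=o(\zeta N)$. Thus step 2 loses $O(\zeta N)$ potential and discards at least $N/(2K)$ vertices.

Both step 2 and a split shrink a part by a factor $1-\Omega(1/K)$, so the recursion has depth $O(K\log n)$. This bounds the time, and bounds the total loss in step 2 by $O(|V_0|/\log n)$. The rounding in step 3 loses weight at most $K^{-2}$ per vertex. So a split along $S$ loses at most $2\|S\|/\log^2n$ potential, and all splits lose $O(|V_0|/\log n)$. The output parts therefore have total potential, and hence total size, at least $|V_0|/7$.

In an output part, $\deg(X)\ge D(|X|-2N/K)$ for each subset $X$ of a side. In particular, the sides differ by at most $2N/K$. The routing shows that $|\partial S|\ge D(\|S\|-N/K)/g$ for every $S$. Since $\|X\cup Y\|\ge\mu(X)$, identity \eqref{count} gives \eqref{init} with $\phi_0=1/g$.
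\end{proof}

\subsection{Balancing}
\begin{lemma}\label{balance}
Let $\eps=n^{-o(1)}$ be at most $1$, and let $\theta=\eps/1000$. Let $d\ge\eps^{-2}\log^2n$, $Kd\le D\le2K^2d$ and $\sigma\ge1/d$. Let $G$ be a $\sigma$-spread bipartite multigraph with at most $N$ vertices and degree bound $D$. It has integer demands $k(a)\in[d/2,2d]$ on $A$ and integer offsets $o(b)\in[0,d/2]$ on $B$. It undergoes $t$ updates in batches. An update inserts or deletes an edge, deletes an isolated vertex, or changes a demand or offset by one.

We can maintain $F\subseteq E(G)$, with $\Oh(dN+t)$ changes and in time $\Oh(K^2(dN+t))$, so that after each batch one of the following holds.
\begin{enumerate}
\item[(i)] We have $\deg_F(a)=k(a)$ on $A$ and $o(b)+\deg_F(b)\le(1+\eps)d$ on $B$. Each $a\in A$ has at most $\mathrm{poly}(\eps^{-1}\log n)\,\sigma d$ edges of $F$ into each test set.
\item[(ii)] We report, in additional time $\Oh(D(|X|+|Y|))$, sets $X\ne\emptyset$ and $Y$ with
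\[
e(X,\bar Y)\le\theta D|X|\qquad\text{and}\qquad (1+\eps/4)\,d|Y|\le k(X)+o(Y).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $I=O(\log n/\eps)$ with $(1+\eps/8)^I>N$, and put $\gamma=\lfloor\eps d/(8I+4)\rfloor\ge1$. Edges of $F$ are called \emph{selected}. The load of $b$ is $\ell(b)=o(b)+\deg_F(b)$. Each $b$ publishes to its neighbors a value $\tilde\ell(b)$, which it refreshes to $\min\{\ell(b),2d\}$ whenever the two differ by $\gamma$. The \emph{pool} of $a$ consists of its $\lfloor\theta D\rfloor$ edges of lowest published value, and $\tau(a)$ is the largest value in the pool. If $a$ has too few edges to fill a pool, it selects no new edges, and $(\{a\},\emptyset)$ satisfies (ii).

After a batch, each $a$ drops edges or selects pool edges until it meets its demand. Then, while some selected edge $ab$ has $\tilde\ell(b)>\tau(a)+4\gamma$, we perform a \emph{move}: replace this edge by an unselected pool edge of $a$. Put $C=\lceil4d/\gamma\rceil$. After every $Cd$ such selections, $a$ \emph{restarts}: it drops all its edges and selects them afresh from its pool.

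\emph{Choosing an edge.}
Vertex $a$ counts, for each test set $\Omega$, the number $n_\Omega$ of its selections into $\Omega$ since its last restart began. Let $u=\lceil\sigma d\rceil$. The price of an edge $ab$ is $\sum_{\Omega\ni b}2^{\lfloor n_\Omega/u\rfloor}$, and $a$ always selects a cheapest unselected pool edge. Let $\Psi=\sum_\Omega2^{n_\Omega/u}$. The prices at $a$ sum to at most $\sigma D\Psi$, and at least $\theta D/2$ pool edges are unselected. So a selection increases $\Psi$ by at most $(2/u)(2\sigma\Psi/\theta)\le4\Psi/(\theta d)$. Initially $\Psi=r^2$, and at most $(C+2)d$ selections are counted. Hence $n_\Omega=O(u(\log n+C/\theta))$, as (i) requires. In particular, prices have $n^{o(1)}$ bits.

\emph{Time.}
Consider the potential $\sum_b\sum_{i=1}^{\ell(b)}\min\{i,2d\}$. A move decreases it by at least $2\gamma$, and a restart increases it by at most $4d^2$. Each of the other $U=O(dN+t)$ selections and offset increments increases it by at most $2d$. So the number $M$ of moves satisfies
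\[
2\gamma M\le2dU+4d^2(M+U)/(Cd)\le2dU+\gamma(M+U),
\]
and $M=\Oh(U)$. Each $a$ keeps its edges in search trees ordered by published value, with subtree minima of the prices. A publication costs $\Oh(D)$ and occurs once per $\gamma$ load changes. Repricing the edges of $a$ costs $\Oh(D)$ and occurs once per $u$ counter increments or per restart. Each selection increments $r$ counters, and we may assume $\sigma\ge1/r$, since $r$ test sets cover $B$ (for smaller $\sigma$, either $\sigma\ge\theta/(2r)$ or no pool can be filled). Thus each change costs $\Oh(D/d)$.

\emph{The alternative.}
Let $Y_i=\{b:\tilde\ell(b)\ge(1+\eps)d-\gamma-4\gamma i\}$. If $Y_0=\emptyset$, then (i) holds. Otherwise, take the first $i$ with $|Y_{i+1}|\le(1+\eps/8)|Y_i|$; it satisfies $i\le I$. Put $Y=Y_{i+1}$, and let $X$ be the set of vertices with a selected edge into $Y_i$. No move is possible, so all non-pool edges of $X$ end in $Y$. This gives the first inequality in (ii). Loads in $Y_i$ are at least $(1+\eps/2)d$, so $X\neq\emptyset$ and $k(X)+o(Y)\ge(1+\eps/2)d|Y_i|\ge(1+\eps/4)d|Y|$.
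\end{proof}

\subsection{Sparsification}
\begin{lemma}\label{sparse}
For each $\phi=n^{-o(1)}$, $\phi\le1$, there is $\phi'=n^{-o(1)}$, $\phi'\le\phi$, with the following property. Let $\eps=n^{-o(1)}$ satisfy $\log n/r\le\eps\le\phi'$, and put $\iota=\phi\eps/(10^6c_0)$. Let $d\ge r^2$, $2Kd\le D\le2K^2d$ and $\sigma\ge1/r$.

Let $G$ be a $\sigma$-spread bipartite multigraph with at most $N$ vertices and degree bound $D$, undergoing $t$ edge updates and deletions of isolated vertices, in batches. Suppose that initially and after each batch $|A|\ge N/4\ge K$, $|B|\le(1+\iota)|A|$, and
\begin{equation}\label{weak}
\nu(X,Y)\ge|X|+\phi\,\mu(X)-\iota|A|\qquad\text{for all }X,Y.
\end{equation}
Then we can maintain a multigraph $H$ of copies of edges of $G$, with $\Oh(dN+t)$ changes and in time $\Oh(K^2(dN+t))$, so that after each batch one of the following holds.
\begin{enumerate}
\item[(i)] The graph $H$ has degree bound $2d$. With respect to this bound it is $\mathrm{poly}(\eps^{-1}\log n)\sigma$-spread, and
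\begin{equation}\label{strong}
\nu_H(X,Y)\ge(1-\eps)|X|+\phi'\mu(X)\qquad\text{for all }X,Y.
\end{equation}
\item[(ii)] We report, in additional time $\Oh(D(|X|+|Y|))$, an \emph{obstruction}: a pair with $0<|X|\le|A|/2$ and $|Y|+8e_G(X,\bar Y)/D\le(1+\phi/4)|X|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in phases. A new phase starts at the end of a batch once $\eps dN/\log^2n$ updates have occurred in the current phase.

\emph{Starting a phase.}
Let $S=X\cup Y$ and $\beta=\big||X|-|Y|\big|$. Applying \eqref{weak} to $(X,Y)$ or to $(\bar X,\bar Y)$ gives $4|\partial S|/D\ge\beta+\phi\mu(X)-2\iota|A|$. As $\|S\|\le2\mu(X)+\beta+\iota|A|$, we get
\[
4|\partial S|/D\ge\phi\|S\|/2-3\iota|A| .
\]
Build the expander of Fact~\ref{exp} on $A$. Apply Lemma~\ref{route} to $D$ copies of each of its edges, with parameters $\phi/16$ and $z=\eps|A|/1000$. The last inequality excludes a cut, so we obtain paths with congestion $g$.

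Put $\kappa=\phi/100$, $\eta=\phi/(1000c_0g)$ and $\phi'=\eta/2$. For each expander edge, draw $\lceil\eta d\rceil$ of its $D$ copies uniformly and independently. A draw is \emph{dead} if its copy has no path, or if its path has since lost an edge. Let $W$ be the union, with multiplicities, of the paths of the live draws. Let $w(v)=\deg_W(v)$, and let $\dead(a)$ count the dead draws of expander edges at $a$. Fact~\ref{round} ensures that initially:
\begin{itemize}
\item $w(v)\le\kappa d$ for all $v$, since its mean is at most $2\eta dg$;
\item each $a$ has at most $\sigma d$ edges of $W$ into each test set;
\item each edge of $G$ is used $O(\log n)$ times;
\item $O(\eta dz+\log n)$ draws are dead.
\end{itemize}
Throughout the phase, therefore, $\dead(A)\le\eps d|A|/200$. Also $\dead(a)\le c_0\lceil\eta d\rceil\le\kappa d$.

\emph{During a phase.}
Run Lemma~\ref{balance} with
\[
k(a)=d-w(a)+\dead(a),\qquad o(b)=w(b),
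\]
and let $H=W+F$. Starting a phase costs $\Oh(ND)$ time, and $W$ undergoes $O(dN)$ changes in a phase. The claimed time and number of changes follow.

In case (i) of Lemma~\ref{balance}, we have $\deg_H(a)=d+\dead(a)$ and $\deg_H(b)\le(1+\eps)d$. Each draw of an expander edge leaving $X$ is either dead or has a path that leaves $X\cup Y$. So \eqref{count} gives
\[
(1+\eps)d|Y|+2e_H(X,\bar Y)\ \ge\ d|X|+\dead(X)+|\partial_H(X\cup Y)|\ \ge\ d|X|+\eta d\,\mu(X),
\]
which implies \eqref{strong}.

In case (ii), suppose first that $|X|>|A|/2$. Then \eqref{weak} gives $|Y|\ge(1-\eps/100)|X|+\phi|\bar X|$. On the other hand, $w(A)=w(B)$ implies $w(Y)-w(X)\le w(\bar X)\le\kappa d|\bar X|$. Hence $(1+\eps/4)|Y|\le(1+\eps/100)|X|+\kappa|\bar X|$, a contradiction. So $|X|\le|A|/2$. Finally, $d|Y|\le k(X)+o(Y)$ gives $(1-\kappa)|Y|\le(1+\kappa)|X|$. Since $3\kappa+8\theta\le\phi/4$, the pair is an obstruction.
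\end{proof}

\subsection{Short paths}
\begin{lemma}\label{paths}
Let $N=n^{\Theta(1)}$ and $\psi=n^{-o(1)}$. A digraph of maximum degree $n^{o(1)}$ undergoes insertions and deletions of arcs and nodes. Whenever it is queried, it has between $N/4$ and $N$ nodes and is $\psi$-expanding. Then $t$ updates and queries for a simple directed path between two given nodes take total time $\Oh(N+t)$.
\end{lemma}
\begin{proof}
Run Fact~\ref{bps}, ignoring insertions. Restart it at a query if more than $N/n^{o(1)}$ updates have occurred since the last start, with the factor chosen so that $Z$ contains half of the current nodes at every query. It remains to find short paths to $Z$. Paths from $Z$ are symmetric.

Let $\Delta$ exceed the maximum total degree. Keep integer labels $y_v\in[0,R]$, with $y_v=0$ on $Z$, where $R=n^{o(1)}$ is sufficiently large. Before answering a query, change single labels by $\pm1$ as long as this decreases
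\[
\Phi=\sum_{(u,v)}\max\{y_u-y_v,0\}^2-\Delta\sum_vy_v .
\]
An update changes $\Phi$ by $\Oh(1)$, a label change decreases it by at least one, and $\Phi\ge-\Delta RN$. So this takes amortized time $\Oh(1)$.

Call $\max\{y_u-y_v,0\}$ the \emph{drop} of the arc $(u,v)$. If $y_v\ge1$, then lowering $y_v$ does not help, so the total drop out of $v$ exceeds the total drop into $v$ by at most $\Delta$. Sum this over $S_j=\{v:y_v\ge j\}$, where $j\ge1$. Arcs entering $S_j$ have drop zero, so the arcs leaving it have total drop at most $\Delta|S_j|$. There are at least $\psi|S_j|$ of them, and so half of them have drop at most $b=\lceil2\Delta/\psi\rceil$. Hence $|S_{j-b}|\ge(1+\psi/(2\Delta))|S_j|$, and all labels are $O(\Delta^2\psi^{-2}\log n)<R$.

Thus every $v\notin Z$ is allowed to raise its label, and doing so does not help. This forces $v$ to have an out-neighbor with a smaller label. Following such neighbors reaches $Z$ within $R$ steps. Concatenate the three paths and remove cycles.
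\end{proof}

\subsection{Proof of Theorem~\ref{cluster}}\label{sec:assemble}
\paragraph{Parameters.}
Let $T=L+4$. Starting from $\phi_0$, let $\phi_{j+1}=\phi_j'$ as in Lemma~\ref{sparse}. Put $\eps_T=\phi_T/2$ and $\eps_j=\phi_j\eps_{j+1}/(10^6c_0)$ for $j<T$. Let $q$ be the product of the spread factors $\mathrm{poly}(\eps_j^{-1}\log n)$. None of these quantities depends on $r$. We fix a prime $r=n^{o(1)}$ with $r\ge(q\log n/\eps_0)^{10}$.

\paragraph{Sparsifying and pruning.}
We turn each multigraph $G$ from Lemma~\ref{extract}, on $N$ vertices, into a cluster. Draw uniform shifts so that every vertex has at most $2D/r$ edges into every test set. This is possible because edge multiplicities are $O(D\log n/\alpha)$.

For each of the two choices of the side $A$, apply Lemma~\ref{sparse} repeatedly, at most $T$ times, until the degree bound is $2r^2$. The $j$th application takes the previous output as its input, with parameters $\phi_{j-1}$ and $\eps_j$. Inequality \eqref{strong} implies \eqref{weak} for the next application and excludes obstructions there. So only the first application can report an obstruction $(X,Y)$. When it does, we \emph{prune} $X\cup Y$: we delete these vertices from $G$ and expel them. Changes are passed down the two chains once neither reports an obstruction. If the damage exceeds $N/r^3$, we expel all members.

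Let $\tau D$ be the number of edges of $G$ removed by the user's deletions, so that $\tau=O(\log n)\cdot\text{damage}$. Let $X_1\subseteq A$ and $Y_1\subseteq B$ be the unions of the obstructions in one direction. Let $X_2\subseteq B$ and $Y_2\subseteq A$ be those in the other. Let $E$ be the sum of $e(X,\bar Y)$ over all obstructions, each evaluated when reported. An original edge from $X_1$ to $B\setminus Y_1$, or from $X_2$ to $A\setminus Y_2$, was either removed by the user or counted in $E$ when its first endpoint was pruned.

Inductively, $o(N)$ vertices were removed before the latest obstruction, so $\mu(X_i)\ge|X_i|/2$ in the original graph. Put $x=|X_1|+|X_2|$. Adding \eqref{init} for the two pairs gives
\[
(1+\phi_0/2)x-6N/K\ \le\ |Y_1|+|Y_2|+8E/D+8\tau\ \le\ (1+\phi_0/4)x+8\tau .
\]
So $O((\tau+N/K)/\phi_0)=o(N/r^2)$ vertices are pruned, which continues the induction. The current graph satisfies \eqref{init} with an extra error of at most $4\tau$ plus the number of removed vertices. Hence the hypotheses of the first application, where $\iota=\eps_0$, continue to hold.

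\paragraph{Balancing the sides.}
On each side, fix at the start a test set containing at least $N/(3r)$ of its vertices. While one side has more members, expel a member from its fixed test set. Such a vertex stays in $G$ as a \emph{ghost}. It is never matched, and we ignore later updates to its edges. The number of ghosts is at most $2N/K$ plus the number of other departures. This proves (a).

\paragraph{The matching.}
Let $O^*$ consist of $O$ and the ghosts. The two final sparsifiers are $(2q/r)$-spread, and $O^*$ lies in $O(\log^4n)$ test sets. Let $X$ be at most half of a side, and let $Y$ be its set of neighbors outside $O^*$ in the sparsifier for that side. Then $\nu(X,Y)\le|Y|+O(q\log^4n/r)|X|$, so \eqref{strong} yields
\begin{equation}\label{hall}
|Y|\ge(1+\phi_T/4)|X| .
\end{equation}
Let $H$ be the union of the two sparsifiers, with $O^*$ removed. We keep a bijection $\pi:B\setminus O^*\to A\setminus O^*$. After a batch, vertices without partners are paired arbitrarily. A pair is \emph{false} if it is not an edge of $H$.

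Form the digraph on $A\setminus O^*$ with an arc $(a,\pi(b))$ for each edge $ab$ of $H$. By \eqref{hall} for both sides, it is $(\phi_T/4)$-expanding, whatever $\pi$ is. To remove a false pair containing $a$, use Lemma~\ref{paths} to find a path to $a$ from one of its out-neighbors. This closes a simple cycle. Pair its nodes along the edges of $H$ that define its arcs. The false pair disappears, and none is created.

Each change to $H$ or $O^*$ creates $O(1)$ false pairs. Each cycle has length $\Oh(1)$ and causes $\Oh(1)$ updates to the digraph. Every graph in the two chains undergoes $\Oh(ND)$ updates in total. This proves (b) and the time bound for a cluster.

\paragraph{Packing.}
Repeatedly set aside a vertex of degree at most $\alpha$ in $J$, letting it own its remaining edges. If a nonempty graph remains, apply Lemma~\ref{extract}, initialize the clusters, remove their members, and repeat. The $o(N)$ vertices expelled during an initialization stay in the graph; the bounds above have enough slack to count only the others as initial members. Each iteration removes a $K^{-O(1)}$ fraction of the remaining vertices, so the total time is $K^{O(1)}m$. \qed

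\section{Algorithm description}
\subsection{Instances and levels}
\begin{definition}\label{inst}
In an \emph{instance}, every vertex has a rank in $\{1,\dots,L,\infty\}$. Vertices of finite rank are \emph{thieves}. There are two kinds of \emph{items}, with no parallel copies: \emph{edges} join non-thieves, and \emph{arcs} lead from a thief to a vertex of strictly larger rank, called the head. The rank of an arc is that of its tail. A \emph{solution} is a matching of items that covers every thief and an endpoint of every edge.

The instance has \emph{scale} $s$ if each vertex lies in $\Oh(s)$ items and each finite rank $i$ in use has fixed parameters $s\le p_i\le P_i/r^2$, with $P_i=\Oh(s)$, such that:
\begin{itemize}
\item each thief of rank $i$ has between $P_i$ and $2P_i$ outgoing arcs;
\item each vertex is the head of at most $p_i$ arcs of rank $i$.
\end{itemize}
\end{definition}

Updates arrive in batches, and these conditions hold between batches. Inserting or deleting an item has \emph{cost} $1$. Changing the rank of a vertex has cost $s$ and requires deleting all its previous outgoing arcs. Initially there are no items and no thieves.

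Level $h$ maintains a solution for an instance of scale $s=K^{L+1-h}$ whose finite ranks are below $h$. Level $1$ is the input graph with no thieves, so its solution is a maximal matching. Level $L-2$, of scale $K^3$, is solved directly in Section~\ref{sec:last}. We now describe a level $h\le L-3$. It maintains the instance of level $h+1$, whose scale is $\alpha=s/K$.

The level keeps vertex-disjoint clusters, each with a \emph{class}. A cluster of finite class $i$ is made of arcs. One side consists of thieves of rank $i$, and the other of \emph{captives} of a common larger rank. A cluster of class $\infty$ is made of edges. Each class has a bucket structure of vertices.

A vertex is \emph{reset} when its rank changes, or when $\alpha$ of its items have been inserted or deleted since its last reset. A reset deletes it from its cluster, if any. A vertex that is reset or leaves a cluster is queued in the class of its rank, with two exceptions noted below. A batch is handled as follows.
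\begin{enumerate}
\item Apply the updates, report deleted items to the clusters, and perform the resets.
\item For $i=1,\dots,h-1,\infty$, in this order, insert the vertices queued in class $i$.
\item Update the ports.
\item Update the instance of level $h+1$ and pass it the changes as a batch.
\item Lift its new solution.
\end{enumerate}

\subsection{Absorbing thieves}
\paragraph{High-level idea.}
A port will represent roughly $K$ vertices, so we must first reduce the in-degrees by roughly $K$. Each thief either joins a cluster or \emph{settles} on a set of \emph{approved} arcs whose heads are in low demand.

\paragraph{Description.}
To process a bucket of finite class $i$, first dissolve the clusters built by the buckets merged into it. Their captives are queued. Their thieves are already in the bucket and are not queued.

We then work in rounds on the set $Y$ of thieves in the bucket that have neither joined a cluster nor settled in this processing. At the start of a round, a vertex is \emph{blocked} if it is a captive in a cluster of class at most $i$. It is \emph{popular} if it is not blocked and receives more than $\alpha$ arcs from $Y$.
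\begin{enumerate}
\item Draw a set $S$, taking each popular vertex with probability $1/r$. Ensure that \emph{every} thief of the instance, of any rank $j$, has at most $4P_j/r$ arcs into $S$. Also ensure that each $y\in Y$ with at least $P_i/2$ popular heads has at least $P_i/(4r)$ arcs into $S$.
\item For each rank $j>i$ in turn, apply Theorem~\ref{cluster} to the arcs from the still unabsorbed part of $Y$ to the vertices of rank $j$ in $S$. A new captive is deleted from its previous cluster, if any, which has class greater than $i$. It is removed from its bucket or queue, and is not queued.
\item For each unabsorbed $y\in Y$, approve:
\begin{itemize}
\item its arcs into blocked heads that were inserted after the head was captured;
\item its arcs into heads that are neither blocked nor popular;
\item its arcs into unabsorbed vertices of $S$ that are owned by the head.
\end{itemize}
If there are at least $P_i/(16r)$ such arcs, $y$ settles. Otherwise the approvals are withdrawn and $y$ proceeds to the next round.
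\end{enumerate}

\begin{lemma}\label{halve}
Each round at least halves $|Y|$ and approves at most $\alpha$ arcs into any vertex.
\end{lemma}
\begin{proof}
A captive has received fewer than $\alpha$ new items since its capture, as it has not been reset. This gives the second claim for blocked heads. For other heads it is immediate.

We prove the first claim by induction over time. Every blocked vertex was captured in a round of a bucket that still exists, and there are $O(\log^2n)$ such rounds. An arc of $y\in Y$ that has been present since its head was captured was counted in step 1 of that round, when $y$ had the same rank. So $y$ has $O(P_i\log^2n/r)\le P_i/4$ such arcs.

Suppose that $y$ proceeds to the next round. Then it has at least $P_i/2$ popular heads, and so at least $P_i/(4r)$ arcs into $S$. Fewer than $P_i/(16r)$ of them were approved, and $y$ owns at most $(L+1)\alpha$. Therefore at least $P_i/(8r)$ of them lead to new captives. There are at most $|Y|$ new captives, each receiving at most $p_i$ arcs of rank $i$. So at most $8rp_i|Y|/P_i\le|Y|/2$ thieves proceed.
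\end{proof}

\subsection{Absorbing edges}
To process a bucket $Y$ of class $\infty$, take the edges that touch $Y$ and join two non-members. Split them into $\lceil\log n\rceil$ bipartite graphs according to the first bit in which the names of their endpoints differ. Apply Theorem~\ref{cluster} to these graphs in turn, omitting vertices already absorbed. Absorbed vertices are removed from their buckets. At most $2|Y|$ vertices are absorbed, since each cluster has a perfect matching of edges touching $Y$. The remaining edges receive owners, with $O(\alpha\log n)$ edges per vertex.

\subsection{Ports}
When a cluster with $N$ members is created, partition each side into $\lceil N/(10rK)\rceil$ \emph{blocks} of size $O(rK)$. On each side, fix a test set containing at least $N/(2r)$ members, and cut these members into disjoint \emph{groups} of size $2K$. Give each block its own group on its side. When fewer than $K$ members remain in that group, replace it by an unused group with at least $K$ members the next time the block is processed. By Theorem~\ref{cluster}(a), groups do not run out.

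Each block has a \emph{port}, chosen from its group. The blocks of all clusters form one bucket structure. A block is queued when it is created and when its port leaves the cluster. It is removed when its cluster ceases to exist. To process a bucket, draw for each block a uniform member of its group as its port. Ensure that every vertex has $\Oh(\alpha)$ edges to these ports and receives $O(p_i/K)$ arcs of each rank $i$ from them. If a port is a thief, all its outgoing arcs at this moment are approved.

A vertex is \emph{visible} if it is a port or a non-member. The \emph{fiber} of a port consists of the port and the non-port members of the block that chose it. The fiber of a non-member is the vertex itself. Fibers partition the vertices and have size $O(rK)$. All vertices of a fiber have the same rank.

An \emph{event} occurs at a vertex when it is reset, is processed in the bucket of a class, joins or leaves a cluster, is chosen as a port, or ceases to be a port.

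\begin{lemma}\label{light}
After the ports are updated, the following hold.
\begin{enumerate}
\item[(a)] Each visible thief of rank $i$ has at least $P_i/(20r)$ approved arcs. Each vertex receives $O(p_i\log^2n/K)$ approved arcs from such thieves.
\item[(b)] The edges between visible vertices have owners, with at most $\omega$ edges per vertex, for a fixed $\omega$ with $\alpha\le\omega=\Oh(\alpha)$. An owner changes only upon an event at an endpoint.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A visible thief is settled or is a port. It has lost fewer than $\alpha$ approved arcs, as it has not been reset. Its approvals come from an existing bucket. Sum the bounds of Lemma~\ref{halve} and of the port choice over the existing rounds and buckets, using $\alpha\le p_i/K$.

(b) Suppose that the edge has a port endpoint $v$; if it has two, take the smaller name. If the edge has been present since $v$ was last chosen, the other endpoint owns it. Otherwise $v$ does. Each port bucket thus gives a vertex $\Oh(\alpha)$ edges, and each port owns fewer than $\alpha$ new edges.

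For an edge between non-members, consider the last time an endpoint was processed in class $\infty$. Both endpoints have been non-members since then, and that bucket still exists. If the edge has been present since then, it keeps the owner it received. Otherwise, or if there is no such time, the endpoint with the smaller name owns it. Each vertex has fewer than $\alpha$ edges of the latter kind, because a reset causes it to be processed.
\end{proof}

\subsection{The next instance}
Invisible vertices are isolated non-thieves in the next instance. Visible thieves keep their ranks, with parameters
\[
P_i'=\lfloor P_i/(r^3K\log^2n)\rfloor,\qquad p_i'=\lceil p_i\log^4n/K\rceil .
\]

\paragraph{Sampling arcs.}
The visible thieves form another bucket structure. For a member we use the shift fixed by its cluster, and for a non-member we use shift $0$. A bucket is processed as follows.

By Lemmas~\ref{test} and~\ref{light}(a), a greedy choice gives $O(\log^2n)$ test sets such that each thief in the bucket, of rank $i$, has at least $P_i/(40r^2)$ approved arcs into one of them. The indices $(\lambda,\rho)$ of these test sets are \emph{active} as long as the bucket exists. Draw each of these arcs with probability $1/(rK)$, ensuring that:
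\begin{itemize}
\item each thief of rank $i$ gets at least $P_i/(80r^3K)$ arcs;
\item each thief gets $O(\log n)$ arcs into any one fiber;
\item each fiber receives $O(p_i\log^2n/K)$ arcs of rank $i$.
\end{itemize}
Each thief keeps $2P_i'$ of its drawn arcs, leading into distinct fibers, as its \emph{samples}.

A sample is discarded when its arc is deleted or an event occurs at its head. A visible thief is queued when it has an event or has fewer than $P_i'$ samples. A vertex that is no longer a visible thief is removed with its samples.

Each sample $(y,v)$ appears in the next instance as an arc from $y$ to the visible vertex in the fiber of $v$. When a block changes its port, these arcs are redirected. Summing over the buckets, each vertex receives at most $p_i'$ arcs of rank $i$.

\paragraph{Promoting vertices.}
Put $p_h'=\omega$ and $P_h'=r^{4L+2}\omega$. A visible non-thief may be \emph{promoted}. For each visible non-thief $v$, let $c(v)$ count the edges from $v$ to visible, unpromoted vertices that are owned by the other endpoint. We promote $v$ when $c(v)\ge2P_h'$ and demote it when $c(v)<P_h'$, until neither rule applies. Lemma~\ref{cost} will show that this terminates.

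In the next instance, a promoted vertex has rank $h$, and $P_h'$ of its counted edges become its arcs. An arc whose edge is no longer counted is replaced by another. The edges of the next instance are those between visible, unpromoted non-thieves. Each vertex has at most $2P_h'+\omega$ of them.

Arcs lead to larger ranks because each fiber has a single rank. The ratio $P_i/p_i$ starts at $r^{4L+2}$ and drops by at most $r^4$ per level. Hence the next instance has scale $\alpha$.

\subsection{Lifting the solution}
Let $M'$ be a solution of the next instance. Replace each item of $M'$ by the edge or sample that it represents. For each port $u$, put one vertex into the set $O$ of its cluster. This vertex is $v$ if $M'$ covers $u$ by an incoming arc that represents a sample $(y,v)$. Otherwise it is $u$ itself. Add the perfect matchings of the clusters, and call the result $M$.

\begin{lemma}\label{lift}
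Each set $O$ satisfies the conditions of Theorem~\ref{cluster}(b), and $M$ is a solution.
\end{lemma}
\begin{proof}
The set $O$ has one vertex per block, on the side of that block. So it is balanced and has at most $N/10$ vertices. Ports lie in two test sets. The head of a sample has not changed its cluster or shift since it was drawn, so it lies in one of the $O(\log^3n)$ test sets with an active index. This proves the first claim.

Every item of $M'$ at a visible vertex lifts to an item at a vertex of its fiber. So the lifted items form a matching, and the members they use lie in the sets $O$. Hence $M$ is a matching. It covers every invisible vertex, and every vertex covered by $M'$. The latter include all visible thieves and all promoted vertices. An edge with no invisible or promoted endpoint is an edge of the next instance, so one of its endpoints is covered as well.
\end{proof}

\subsection{The last level}\label{sec:last}
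\begin{lemma}\label{base}
For an instance of scale $K^3$, a solution can be maintained in amortized time $K^{O(1)}$ per unit of cost.
\end{lemma}
\begin{proof}
Let $P=\max_iP_i$ and $p=\lfloor P/20\rfloor$. Replace each arc of rank $i$ by $\lceil P/P_i\rceil$ copies. Each thief has at least $20p$ outgoing copies, and each vertex has at most $2LP/r^2\le p$ incoming copies. Contract each matched pair into a \emph{node}; unmatched vertices are nodes too. The copies between distinct nodes form an undirected multigraph in which any node set $S$ spans at most $2p|S|$ edges.

Keep integer heights $y_v\in[0,\lceil\log n\rceil+1]$ on the nodes. Change single heights by $\pm1$ as long as this increases
\[
\sum_{uv}\Big(\min\{y_u,y_v\}+\tfrac12[y_u\ne y_v]\Big)-8p\sum_vy_v .
\]
Each step gains at least $1/2$, and a change to an item or a matched pair alters the sum by $K^{O(1)}$. So such a change takes amortized time $K^{O(1)}$.

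Raising $y_v$ gains between $1/2$ and $1$ for each edge to a node of height at least $y_v$, and nothing for other edges. Since lowering does not help, a node of height $j\ge1$ has at least $8p$ edges to heights at least $j-1$. For $S_j=\{v:y_v\ge j\}$ this gives $8p|S_j|\le4p|S_{j-1}|$, so the top height is never attained. Since raising does not help, each node has at most $16p$ edges to nodes at least as high. Thus every thief has an arc into a node strictly lower than its own.

After a batch, remove deleted items from the matching. For each uncovered thief, follow such an arc. If its head has a mate that is a thief, continue from that mate. Heights decrease, so we get a simple alternating path of length $O(\log n)$. Switching it covers the thief and uncovers at most one vertex, which is not a thief. Update the heights after each switch. Finally, match edges greedily, scanning the new edges and the edges of newly uncovered vertices.
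\end{proof}

\section{Update time analysis}
Consider a level $h\le L-3$ that has received updates of total cost $t$.

\subsection{Counting events}
\begin{lemma}\label{events}
The number of events is $\Oh(t/\alpha)$.
\end{lemma}
\begin{proof}
There are $O(t/\alpha)$ resets. Let $Q_i$ be the number of queuings in class $i$. Then $\Ot(Q_i)$ vertices are processed in class $i$, and $\Ot(Q_i)$ vertices join its clusters, counted with repetitions.

Clusters of class $i$ are damaged only by deleted items, by resets, and by captures into smaller classes. Their total damage is therefore $O(t/\alpha)+\sum_{j<i}\Ot(Q_j)$. A vertex is queued in class $i$ only if it is reset, leaves a cluster of smaller class, or is expelled from a cluster of class $i$. By Theorem~\ref{cluster}(a),
\[
Q_i=\Oh\Big(t/\alpha+\sum_{j<i}Q_j+Q_i/K\Big).
\]
Since $K=n^{\Omega(1)}$, the last term can be moved to the left. There are constantly many classes, so induction gives $Q_i=\Oh(t/\alpha)$. Each queuing of a block is charged to a vertex joining or leaving a cluster. Hence there are $\Oh(t/\alpha)$ port choices too.
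\end{proof}

\subsection{Cost of a level}
\begin{lemma}\label{cost}
The level passes on updates of total cost $\Oh(t)$. Its running time is $K^{O(1)}t$, plus $\Oh(1)$ per change to the solution of the next level.
\end{lemma}
\begin{proof}
An event discards or redirects $\Oh(\alpha)$ samples. A thief is queued for sampling only after an event or after losing $P_i'\ge\alpha$ samples. So $\Oh(t/\alpha)$ thieves are processed for sampling, and each changes $\Oh(\alpha)$ arcs of the next instance.

Let $x$ be the number of promotions and demotions up to any moment. An event at $v$ may change $c(v)$ arbitrarily. Its effect on other counters is limited to the at most $2\omega$ edges that $v$ owns before or after the batch. A promotion or demotion changes at most $\omega$ counters by one, and an edge update changes at most one. Each promotion or demotion of $v$ is either the first since an event at $v$, or follows at least $P_h'$ unit changes of $c(v)$. Hence
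\[
x\le\Oh(t/\alpha)+\big(\Oh(t)+\omega x\big)/P_h' .
\]
As $P_h'\ge2\omega\ge\alpha$, we get $x=\Oh(t/\alpha)$. Each event, promotion or demotion causes updates of cost $\Oh(\alpha)$ in the next instance, including its rank change. Each further counter change or item update causes $O(1)$ updates. This proves the first claim.

For the time, a round on $Y$ has $\Oh(K|Y|)$ popular vertices, each with $\Oh(K\alpha)$ incoming arcs. So the round takes $K^{O(1)}\alpha|Y|$ time. Processing any other bucket takes $K^{O(1)}\alpha$ time per object, and handling an event, promotion or demotion takes $K^{O(1)}\alpha$ time. A cluster takes $K^{O(1)}\alpha$ time per initial member, apart from changes to $O$. By Lemma~\ref{events}, these times sum to $K^{O(1)}t$. Finally, each change to $M'$ or to a port causes $O(1)$ changes to the sets $O$, at $\Oh(1)$ time each. These changes expel no members, so they cause no further events.
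\end{proof}

\subsection{Total runtime}
\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{lift} and~\ref{base}, level $1$ maintains a maximal matching. Suppose that the input graph undergoes $t$ updates. There are constantly many levels, so by Lemma~\ref{cost} each receives updates of total cost $\Oh(t)$.

Let $T_h$ be the running time of level $h$. It also bounds the number of changes to the solution of that level. Lemmas~\ref{base} and~\ref{cost} give
\[
T_{L-2}=K^{O(1)}\,\Oh(t),\qquad T_h=K^{O(1)}\,\Oh(t)+\Oh(T_{h+1}).
\]
The total time is therefore $t\cdot n^{c/L+o(1)}$ for an absolute constant $c$. Choose $L>\max\{4,c/\delta\}$.
\end{proof}

\end{document}
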